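\documentclass[]{amsart}
\usepackage[]{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cC}{{\mathcal C}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{ex}[subsection]{Example}

\begin{document}

\title{Shortening variations of Hodge structure on a curve}
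\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Katz \cite{katz} proved that an irreducible local system on a punctured
line, if it cannot be deformed without changing its local monodromy, can be
reduced to rank one by two invertible operations: twisting by a character and
middle convolution. Such a local system therefore comes from geometry when its
local monodromy is quasi-unipotent. Simpson \cite[conj. 12.4]{simpson-hodge}
conjectures that every local system underlying an integral polarized variation
of Hodge structure comes from geometry. In the language of Arapura
\cite{arapura}, the problem is to decide which representations of the Hodge
theoretic fundamental group are motivic; some integrality is needed \cite{bl}.
There are two main methods. One uses rigidity, as in Katz's work and its
extension to reductive groups by F\ae rgeman \cite{faergeman}. The other applies
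in weight one, where Riemann's theorem supplies a family of abelian varieties.
The results in ranks two and three \cite{cs,ls,mw} rest on these. Neither method
applies directly to a variation which deforms and has a long Hodge filtration.

Here I determine exactly how far Katz's operations can shorten the Hodge
filtration of an irreducible complex variation $V$, with quasi-unipotent local
monodromy, on a punctured line $X$. The answer is read off from one of the Hodge
structures considered in \cite{arapura}, the one on $H^1(X,\End V)$. Its lowest
weight part $IH(\End V)$ is the space of first order deformations that fix the
local monodromy. If this is zero, Katz's theorem applies. Otherwise its extreme
Hodge types are $(-\ell,\ell+1)$ and $(\ell+1,-\ell)$ for some $\ell=\ell(V)\ge 0$.
Write $\len V$ for the difference between the largest and smallest Hodge indices
of $V$. The main result, theorem~\ref{thm:main}, is that
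$$\min\{\len V'\mid V'\text{ is obtained from $V$ by Katz's operations}\}=\ell(V).$$
There is no hypothesis on the rank, the Hodge numbers or the Jordan forms.

The case $\ell\le 1$ bears on Simpson's conjecture. By Griffiths transversality,
moving the complex structure of $X$ can compensate for a deformation of the
monodromy only in the direction $(-1,2)$. So $\ell\le 1$ is the range in which a
local system could underlie a variation merely by a dimension count, with no
visible geometric cause (lemma~\ref{lemma:open}; compare the typical Hodge loci of
\cite{bku}). The theorem says that every non-rigid variation in this range is
obtained by Katz's operations from one of weight one. I deduce Simpson's
conjecture in this range, in every rank and length, when the variation is
integral over an imaginary quadratic field containing its local eigenvalues
(theorem~\ref{thm:simpson}). There is a companion result for orthogonal and
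symplectic variations of weight at most three (theorem~\ref{thm:selfdual}). I do
not prove the conjecture over larger coefficient fields, or for larger $\ell$.

Katz's algorithm lowers the rank at each step. That strategy cannot work here,
because shortening a variation may force its rank up. Instead I construct from
the two extreme Hodge bundles of $V$ an auxiliary \emph{rigid unitary} local
system $K$. The operations which reduce $K$ to rank one are the ones which
simplify $V$. The construction of $K$ uses the perpendicular categories of Geigle
and Lenzing \cite{gl}. It was suggested by the refinement of Schur sequences to
exceptional sequences, due to Derksen and Weyman \cite{dw}, and by Belkale's
construction of rigid unitary local systems from extremal data in the
multiplicative eigenvalue problem \cite{belkale}. The Hodge theory of a single
convolution is due to Dettweiler and Sabbah \cite{ds}; see also
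\cite{simpson-katz}.

\section{Review of variations on curves}

Let $\bar X$ be a smooth connected projective complex curve of genus $g$. Let
$D\subset \bar X$ be a finite set with at least two points, and let
$j:X=\bar X-D\to\bar X$ be the inclusion. Fix $N\ge 1$. A {\em variation} will
mean a polarizable complex variation of Hodge structure on $X$ whose local
monodromy eigenvalues lie in $\mu_N$. Such a $V$ is a direct summand of the real
variation $V\oplus\bar V$, so the results of Schmid, Zucker and Saito
\cite{schmid,zucker,saito} apply to it. An irreducible local system underlies at
most one variation, up to a shift of the bigrading \cite[1.13]{deligne-fin}. I
will call such a shift a {\em renumbering}. The {\em length} $\len H$ of a nonzero
Hodge structure or variation is the difference between the largest and the
smallest $p$ with $Gr_F^pH\not=0$. Put $\len 0=-\infty$.

For a variation $H$ of weight $w$, set
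$$IH(H)=H^1(\bar X,j_*H).$$
This is a pure Hodge structure of weight $w+1$ \cite{zucker}, and it does not
change when $D$ is enlarged. It is the lowest weight part of $H^1(X,H)$. It is
also the highest weight quotient of $H^1_c(X,H)$, by the exact sequence
\begin{equation}\label{eq:Hc}
0\to H^0(X,H)\to\bigoplus_{d\in D}(j_*H)_d\to H^1_c(X,H)\to IH(H)\to 0,
\end{equation}
in which the stalks have weights at most $w$.

An irreducible variation $V$ is {\em rigid} if $IH(\End V)=0$. The polarization
makes $\End V$ a real variation of weight $0$. So $IH(\End V)$ is a real Hodge
structure of weight one, and for non-rigid $V$ we can define $\ell(V)\ge 0$ by
$$\len IH(\End V)=2\ell(V)+1.$$

Let $\X$ be the orbifold obtained from $\bar X$ by giving each point of $D$ the
stabilizer $\mu_N$. Concretely, let $Y\to\bar X$ be the Galois cover with group
$G=H_1(X,\Z/N)$. It has ramification index $N$ over $D$, and a coherent sheaf on
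$\X$ is a $G$-equivariant coherent sheaf on $Y$. Its degree is the degree on $Y$
divided by $|G|$, and this lies in $\frac1N\Z$. Vector bundles on $\X$ are the same
as parabolic bundles on $\bar X$ with weights in $\frac1N\Z\cap[0,1)$. We have
$\Ext^i=0$ for $i>1$, and Serre duality
$\Ext^i(E,F)^*\cong\Ext^{1-i}(F,E\otimes\omega_\X)$. Set
$\chi(E,F)=\dim\Hom(E,F)-\dim\Ext^1(E,F)$. The Riemann-Roch formula for a bundle is
\begin{equation}\label{eq:RR}
\chi(E)=(1-g)\rk E+\deg E-\epsilon(E),
\end{equation}
where $\epsilon(E)$ is the sum of all the parabolic weights. In particular,
$0\le\epsilon(E)\le|D|\rk E$.

Call a bundle {\em positive} if all its nonzero quotients have positive degree,
and {\em negative} if all its nonzero subsheaves have negative degree. These are
conditions on the Harder-Narasimhan slopes, so they are open in families and are
exchanged by duality.

The pullback of a variation $H$ to $Y$ has unipotent local monodromy. The Hodge
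filtration extends to a filtration of the canonical extension by subbundles
\cite{schmid}. Its graded pieces are bundles $\HH^p$ on $\X$, the {\em Hodge
bundles}. Their formation commutes with tensor products and duals. By \cite{ms},
every stable bundle of degree $0$ on $\X$ is the unique Hodge bundle of an
irreducible unitary variation. The local monodromy of that variation is given by
the action of the stabilizer on the fibre.

\begin{lemma}\label{lemma:extreme}
Suppose that $\HH^p=0$ for $p\notin[b,t]$. Then $Gr_F^pIH(H)=0$ for
$p\notin[b,t+1]$, and
$$\dim Gr_F^bIH(H)=h^1(\X,\HH^b),\qquad
\dim Gr_F^{t+1}IH(H)=h^1(\X,(\HH^t)^*).$$
\end{lemma}

\begin{proof}
We work on $Y$ and take $G$-invariants. The Hodge filtration on $H^1(X,H)$ comes
from the logarithmic de Rham complex, and the spectral sequence degenerates at
$E_1$ \cite[\S 13]{zucker}. The $p$th graded complex is
$\HH^p\to\HH^{p-1}\otimes\Omega^1(\log)$. It vanishes for $p<b$, and is $\HH^b$ for
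$p=b$. The residue embeds $H^1(X,H)/IH(H)$ into a sum of quotients of limit mixed
Hodge structures of $H$, twisted by $(-1)$. These have Hodge indices at least
$b+1$. This proves the assertions for $p\le b$. The others follow from the duality
$IH(H)^*\cong IH(H^*)(1)$.
\end{proof}

\begin{lemma}\label{lemma:TB}
Let $V$ be an irreducible variation of length $m>0$. Let $T=\V^t$ and $B=\V^b$ be
its top and bottom nonzero Hodge bundles.
\begin{enumerate}
\item $T$ is positive and $B$ is negative. In particular $\Hom(T,B)=0$.
\item If $V$ is not rigid, then $\ell(V)\le m$, with equality if and only if
$\Ext^1(T,B)\not=0$.
\item If $g>0$, then $V$ is not rigid and $\ell(V)=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The parabolic Higgs bundle $\bigoplus\V^p$ is stable of degree zero
\cite{simpson-harm}. A nonzero subsheaf of $B$ is killed by the Higgs field and has
smaller rank than $V$, so it has negative degree. The same argument for $V^*$
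shows that $T$ is positive. The bottom Hodge bundle of $\End V$ is $T^*\otimes B$,
in degree $-m$, so (2) follows from lemma~\ref{lemma:extreme}. When $g>0$,
\eqref{eq:RR} gives $\chi(T,B)\le\deg(T^*\otimes B)<0$, which proves (3).
\end{proof}

A non-rigid variation of length $0$ has $\ell=0$, again by
lemma~\ref{lemma:extreme}. Thus nothing needs shortening in positive genus. In the
next four sections $\bar X=\PP^1$ and $\infty\in D$.

\section{Middle convolution}

Call an irreducible local system {\em nondegenerate} if it has nontrivial local
monodromy at two or more points of $\C$. This is automatic in rank at least two.
Rank one variations on a punctured line are rigid, so non-rigid variations are
nondegenerate.

For $1\not=\lambda\in\mu_N$, let $L_\lambda$ be the rank one local system on $\C^*$
with monodromy $\lambda$. Let $M=\{(x,y)\in X\times X\mid x\not=y\}$, and let
$q(x,y)=y$. For a nondegenerate variation $V$ of weight $w$, put
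$$C_\lambda V=R^1q_!\big(V(x)\otimes L_\lambda(y-x)\big).$$
The other direct images vanish, because the fibres are affine and the monodromy
about $x=y$ is the scalar $\lambda$. By \cite{saito}, $C_\lambda V$ is an admissible
variation of mixed Hodge structure of weights at most $w+1$. The {\em middle
convolution} $MC_\lambda V$ is its quotient of weight $w+1$. So we have an
isomorphism of Hodge structures
\begin{equation}\label{eq:fibre}
(MC_\lambda V)_y= IH\big(V\otimes L_\lambda(y-\cdot)\big).
\end{equation}
By \eqref{eq:Hc}, the kernel $W_wC_\lambda V$ is the sum of the local systems
$(j_*V)_d\otimes L_\lambda(y-d)$, for $d\in D-\{\infty\}$, and a constant local system
coming from $\infty$. It is therefore a sum of degenerate local systems of rank
one.

We need the following properties; see \cite[2.9.7, 3.3.3, 3.3.6, 5.1]{katz}, and
\cite{ds} for the complex setting. Write $A_d$ for the local monodromy at $d$.
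\begin{enumerate}
\item[(K1)] $MC_\lambda V$ is irreducible and nondegenerate, with local eigenvalues
in $\mu_N$.
\item[(K2)] As local systems, $MC_{\lambda^{-1}}MC_\lambda V\cong V$ and
$(MC_\lambda V)^*\cong MC_{\lambda^{-1}}(V^*)$.
\item[(K3)] For $d\not=\infty$, the rank of $A_d-1$ is the same for $V$ and
$MC_\lambda V$.
\end{enumerate}
A {\em Katz operation} is either some $MC_\lambda$, or the tensor product with a rank
one local system on $X$ with monodromy in $\mu_N$. A {\em Katz transform} of $V$ is
the result of finitely many of these.

\begin{lemma}\label{lemma:parseval}
For nondegenerate variations $V$ and $U$, there is an isomorphism of Hodge
structures
$$IH(MC_\lambda V\otimes U)\cong IH(V\otimes MC_\lambda U).$$
\end{lemma}

\begin{proof}
Let $w$ and $u$ be the weights, and consider the mixed Hodge structure
$$H=H^2_c\big(M,V(x)\otimes U(y)\otimes L_\lambda(y-x)\big)
=H^1_c(X,C_\lambda V\otimes U).$$
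With $J=W_wC_\lambda V$, we have an exact sequence
$$H^1_c(X,J\otimes U)\to H\to H^1_c(X,MC_\lambda V\otimes U)\to H^2_c(X,J\otimes U).$$
The first term has weights at most $w+u+1$. The last term is the space of
coinvariants of $J\otimes U$. It vanishes because $U$ is nondegenerate and the
summands of $J$ are not. Hence $Gr^W_{w+u+2}H= IH(MC_\lambda V\otimes U)$. Since
$L_\lambda(y-x)\cong L_\lambda(x-y)$, we may exchange the roles of $V$ and $U$.
\end{proof}

\begin{cor}\label{cor:invariance}
For nondegenerate variations $K$ and $V$, there is an isomorphism
$$IH(\Hom(MC_\lambda K,MC_\lambda V))\cong IH(\Hom(K,V))$$
up to renumbering. In particular, Katz operations preserve rigidity,
non-rigidity and $\ell$.
\end{cor}

\begin{proof}
Take $U=MC_{\lambda^{-1}}(K^*)$. The isomorphisms in (K2) respect Hodge structures
up to renumbering, because the local systems are irreducible. For the last
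statement take $K=V$, and note that a twist does not change $\End V$.
\end{proof}

So Katz operations can be applied to a non-rigid variation in any order. The next
proposition lets us choose a long sequence of them all at once.

\begin{prop}\label{prop:kernel}
Let $y\in X$. Let $K$ be a rigid irreducible variation on $X-\{y\}$ whose monodromy
at $y$ satisfies $\rk(A_y-1)=1$. Then every non-rigid irreducible variation $V$ on
$X$ has a Katz transform $V'$ on $X$ such that
$$V'_y\cong IH(\Hom(K,V))$$
as Hodge structures, up to renumbering.
\end{prop}

\begin{proof}
We run Katz's algorithm \cite[5.2]{katz} on $K$, taking care never to twist at $y$,
and apply each step to $V$ as well. By corollary~\ref{cor:invariance}, the right
side does not change. We use induction on $n=\rk K$.

Suppose that $n=1$. After a twist by a local system on $X$, we have
$K^*=L_\lambda(y-\cdot)$ with $\lambda\not=1$. Then $V'=MC_\lambda V$ works by
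\eqref{eq:fibre}.

Suppose that $n\ge2$. For $d\in D\cup\{y\}$, let $e_d$ be the largest dimension of
an eigenspace of the monodromy $A_d$ of $K$. After a twist by a local system on
$X$, this maximum is attained by the eigenvalue $1$ at each finite point of $D$. At
$y$ the same is true by hypothesis. The centralizer of $A_d$ has dimension
$z_d\le ne_d$, because $\C^n$ is generated by $e_d$ elements as a
$\C[A_d]$-module. Rigidity gives
$$2=\chi(\PP^1,j_*\End K)=2n^2-\sum_d(n^2-z_d),$$
and therefore
$$\sum_d(n-e_d)<2n.$$
Let $\lambda$ be an eigenvalue of $A_\infty$ with an eigenspace of dimension
$e_\infty$. If $\lambda=1$, then $\chi(\PP^1,j_*K)=2n-\sum(n-e_d)>0$. This is
impossible, since $H^0$ and $H^2$ vanish. So $\lambda\not=1$. For a general point $u$,
the local system $L_\lambda(u-\cdot)$ has monodromy $\lambda$ at $u$ and
$\lambda^{-1}$ at $\infty$. Taking the Euler characteristic in \eqref{eq:fibre} gives
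$$\rk MC_\lambda K=n+\sum_d(n-e_d)-2n<n.$$
By (K1), (K3) and corollary~\ref{cor:invariance}, the pair
$(MC_\lambda K,MC_\lambda V)$ again satisfies the hypotheses.
\end{proof}

\section{Orthogonal bundles}\label{section:orth}

Throughout this section and the next, $T$ and $B$ are nonzero bundles on $\X$ such
that
\begin{enumerate}
\item[(O1)] $T$ is positive and $B$ is negative,
\item[(O2)] $\Ext^1(T,B)=0$.
\end{enumerate}
The aim is to show that a rigid bundle accounts for the vanishing in (O2).

For a class $\mathcal A$ of coherent sheaves, let $\mathcal A^\perp$ be the category
of coherent sheaves $E$ with $\Hom(A,E)=\Ext^1(A,E)=0$ for all $A\in\mathcal A$. It is
closed under extensions, images, kernels and cokernels \cite{gl}. Indeed, the
image of a map between two of its objects has no $\Hom$ from $A$ because it is a
subsheaf of one, and no $\Ext^1$ from $A$ because it is a quotient of the other.
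The rest follows from the long exact sequence. Define
$$\cP=\{E\mid\Hom(E,B)=\Ext^1(E,B)=0\}=(B\otimes\omega_\X^{-1})^\perp.$$
Let $\cQ$ be the class of torsion sheaves in $\cP$, and let
$$\cC=\cP\cap\cQ^\perp.$$
Then $T\in\cP$. We will use the following observations repeatedly.
\begin{enumerate}
\item[(a)] If $F\subseteq E\in\cP$ and $\Hom(F,B)=0$, then $F\in\cP$. This is because
$\Ext^1(E,B)$ surjects onto $\Ext^1(F,B)$. The condition $\Hom(F,B)=0$ holds if $F$
is torsion, or if $F$ contains a semistable bundle of the same rank and of
nonnegative degree.
\item[(b)] Sheaves in $\cQ$ are supported on $D$, since a nonzero torsion sheaf at
an ordinary point has nonzero $\Ext^1$ with $B$.
\item[(c)] The objects of $\cC$ are bundles, since their torsion subsheaves lie in
$\cQ$ by (a). So $\cC$ is an abelian category whose objects have finite length,
bounded by the rank.
\item[(d)] A positive bundle $E$ lies in $\cC$ if and only if $\chi(E,B)=0$ and
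$\chi(Q,E)=0$ for all $Q\in\cQ$. So if one member of a connected family of positive
bundles lies in $\cC$, then they all do.
\end{enumerate}

\begin{lemma}\label{lemma:enlarge}
There is a positive bundle $\tilde T\in\cC$ containing $T$ with $\tilde T/T\in\cQ$.
\end{lemma}

\begin{proof}
By \eqref{eq:RR} applied to $E^*\otimes B$, the bundles $E\in\cP$ of a given rank
have bounded degree. Among those which contain $T$ and have the same rank as $T$,
choose $\tilde T$ of maximal degree. Then $\tilde T/T\in\cQ$. Any quotient of
$\tilde T$ is an extension of a torsion sheaf by a quotient of $T$, so $\tilde T$ is
positive.

If $\tilde T\notin\cC$, then $\Ext^1(Q,\tilde T)\not=0$ for some $Q\in\cQ$. We may
take $Q$ to be simple in $\cP$. Choose a nonsplit extension
$0\to\tilde T\to E\to Q\to0$. The torsion subsheaf of $E$ lies in $\cP$ by (a), and
it maps injectively to $Q$. It does not map onto $Q$, so it is zero. Thus $E$ is a
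bundle, which contradicts maximality.
\end{proof}

By a {\em positive simple} I will mean a positive bundle which is a simple object
of $\cC$. Every nonzero positive object of $\cC$ has one as a quotient.

\begin{lemma}\label{lemma:sub}
Let $S$ be a positive simple and $\Lambda$ a finite dimensional vector space. Any
subbundle $F\subseteq S\otimes\Lambda$ with $\Hom(F,B)=0$ equals $S\otimes\Lambda'$ for
some subspace $\Lambda'$. In particular, $S$ is stable.
\end{lemma}

\begin{proof}
By (a), $F\in\cP$. For $Q\in\cQ$, the outer terms of
$$\Hom(Q,(S\otimes\Lambda)/F)\to\Ext^1(Q,F)\to\Ext^1(Q,S\otimes\Lambda)$$
vanish, so $F\in\cC$. Since $S$ is simple in $\cC$ and $\End S=\C$, the first
statement follows. If a proper nonzero subbundle of $S$ had nonnegative degree,
then the first step of its Harder-Narasimhan filtration would contradict that
statement. As $\deg S>0$, it follows that $S$ is stable.
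\end{proof}

The next proposition is the key point. It is close in spirit to Faltings' theorem
on complete families of bundles that avoid a theta divisor \cite{faltings}.

\begin{prop}\label{prop:rigid}
Every positive simple $S$ satisfies $\Ext^1(S,S)=0$.
\end{prop}

\begin{proof}
The moduli space of stable bundles on $\X$ is smooth at $S$, with tangent space
$\Ext^1(S,S)$. If this is nonzero, there is a family of stable bundles $\cS_z$ over
a smooth connected curve, with $\cS_{z_0}=S$, whose members are not all isomorphic.
By Langton's theorem \cite{langton}, it extends to a family $\cS$ of semistable
bundles over the smooth projective model $Z$ of the curve. (Langton modifies an
arbitrary extension along maximal destabilizing subsheaves. These are unique, so
his construction is $G$-equivariant on $Y$.) Every $\cS_z$ is semistable of positive
degree. So it is positive, and it lies in $\cC$ by (d).

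Let $p$ and $\rho$ be the projections of $\X\times Z$ to $\X$ and $Z$. Choose a line
bundle $L_0$ on $Z$ with $R^1p_*(\cS\otimes\rho^*L_0)=0$. Choose another line bundle
$L_1$ such that $L_1$ and all the $L_1(-z)$ are globally generated, and put
$L=L_0\otimes L_1$. Since $R^1p_*$ is right exact, it vanishes on
$\cS\otimes\rho^*L$ and on every $\cS\otimes\rho^*L(-z)$. Therefore the coherent sheaf
$$P=p_*(\cS\otimes\rho^*L)$$
surjects onto every $\cS_z$.

I claim that $P\in\cC$. Let $A$ be $B\otimes\omega_\X^{-1}$ or an object of $\cQ$.
The perfect complex $R\rho_*R\mathcal Hom(p^*A,\cS)$ on $Z$ has fibres
$R\Hom(A,\cS_z)=0$, so it is zero. Hence
$$R\Hom(A,P)=R\Gamma\big(Z,L\otimes R\rho_*R\mathcal Hom(p^*A,\cS)\big)=0,$$
as claimed.

Each $\cS_z$ has a simple quotient in $\cC$, which must be one of the finitely many
composition factors $S'$ of $P$. So the closed sets $\{z\mid\Hom(\cS_z,S')\not=0\}$
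cover $Z$, and one of them is all of $Z$. Taking $z=z_0$ shows that the
corresponding $S'$ is isomorphic to $S$. Thus every $\cS_z$ has a nonzero map to
$S$. This map is surjective because $S$ is simple, and so it is an isomorphism
because the ranks agree. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:S}
There is a positive simple $S$ with $\chi(T,S)>0$.
\end{cor}

\begin{proof}
We use a genericity argument of Schofield \cite{schofield}. Suppose that two
positive simples $S,S'$ have the same rank, degree and parabolic weights. Then
$\chi(S,S')=\chi(S,S)=1$, so there is a nonzero map between them and they are
isomorphic. Hence there are only countably many positive simples.

The stack of bundles on $\X$ is smooth. So $\tilde T$ belongs to a family $E_v$, over
a smooth irreducible variety, whose Kodaira-Spencer map is everywhere surjective.
After shrinking the base, all the $E_v$ are positive, and so lie in $\cC$ by (d).
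Each has a positive simple quotient. An irreducible complex variety is not a
countable union of proper closed subsets. Therefore one positive simple $S$
satisfies $\Hom(E_v,S)\not=0$ for all $v$.

For general $v$, a nonzero map $f:E_v\to S$ extends over a neighbourhood of $v$, by
cohomology and base change. It thus extends to every first order deformation of
$E_v$, which means that
$$f_*:\Ext^1(E_v,E_v)\to\Ext^1(E_v,S)$$
is zero. But $f$ is surjective and $\Ext^2=0$, so $f_*$ is surjective. Hence
$\Ext^1(E_v,S)=0$ and $\chi(\tilde T,S)=\chi(E_v,S)>0$. Finally
$\chi(T,S)=\chi(\tilde T,S)$, because $\tilde T/T\in\cQ$.
\end{proof}

\section{Unitary kernels}

Fix $y\in X$. Let $\pi:\X^+\to\X$ be the orbifold obtained by giving $y$ the
stabilizer $\mu_N$ as well. Pullback by $\pi$ preserves degrees and $\Ext$ groups, and
I will often omit it from the notation. A subbundle is determined by its generic
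fibre, so every subbundle of a pullback is a pullback. In particular, $T$ stays
positive and $B$ stays negative on $\X^+$.

\begin{thm}\label{thm:K}
Assume (O1) and (O2). Then there is a stable bundle $\K$ of degree $0$ on $\X^+$ such
that
\begin{enumerate}
\item the fixed space of the stabilizer of $y$ is a hyperplane in the fibre $\K_y$,
\item $\Ext^1(\K,\K)=0$,
\item $\Ext^1(\K,B)=0$,
\item $\dim\Ext^1(T,\K)<\rk T$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $S$ as in corollary~\ref{cor:S}. Let $r=\rk S$ and $s=\deg S>0$. Let
$E=S\otimes S_y^*$, a sum of $r$ copies of $S$. Evaluation at $y$ gives a surjection
$$e:E\to S_y\otimes S_y^*\to\C_y$$
onto the skyscraper sheaf at $y$. Note that $e$ is nonzero on $S\otimes\Lambda$ for
every nonzero subspace $\Lambda\subseteq S_y^*$.

We first show that $rs<1$. Otherwise $\ker e$ has degree $rs-1\ge0$. Let $F$ be the
first step of its Harder-Narasimhan filtration, and let $\bar F$ be the saturation
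of $F$ in $E$. Both lie in $\cP$ by (a). Hence $\bar F/F\in\cQ$, and $F=\bar F$ near
$y$ by (b). So $e$ vanishes on $\bar F$. But $\bar F=S\otimes\Lambda$ with
$\Lambda\not=0$ by lemma~\ref{lemma:sub}, which is a contradiction.

Thus $rs=a/N$ for an integer $0<a<N$. Let $\xi$ be the local coordinate on $\X^+$
with $\xi^N=x-y$. Then $\pi^*\C_y=\OO/\xi^N$. Let $R=\OO/\xi^a$ be its quotient of
degree $a/N$, and use $e$ to define $\K$ by
$$0\to\K\to\pi^*E\to R\to0.$$
This has degree $0$. Near $y$ it is isomorphic to $\OO^{r^2-1}\oplus\xi^a\OO$, which
gives (1).

If $\K$ were not stable, it would have a proper nonzero semistable subbundle $F$ of
nonnegative degree. The saturation of $F$ in $\pi^*E$ is the pullback of a subbundle
of $E$, and it has no nonzero map to $B$. By lemma~\ref{lemma:sub} it is
$\pi^*(S\otimes\Lambda)$, with $0<\dim\Lambda<r$. This maps onto $R$ with kernel $F$.
So $\deg F=s\dim\Lambda-rs<0$, which is a contradiction.

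It remains to compute Euler characteristics. The monomials $\xi^i$ with $0<|i|<N$
are not invariant under $\mu_N$. So the resolution $\xi^a\OO\to\OO$ of $R$ gives
$$\chi(A,R)=\rk A,\qquad\chi(R,A)=0,\qquad\chi(R,R)=1$$
for any bundle $A$ pulled back from $\X$. We have $[\K]=r[S]-[R]$ in the
Grothendieck group. We also have $\chi(S,S)=1$ by proposition~\ref{prop:rigid}, and
$\chi(S,B)=0$. Therefore
\begin{align*}
\chi(\K,\K)&=r^2-r\cdot r-0+1=1,\\
\chi(\K,B)&=0,\\
\chi(T,\K)&=r\,\chi(T,S)-\rk T>-\rk T.
\end{align*}
Since $\K$ is stable of degree $0$, we know that $\End\K=\C$, and
$\Hom(\K,B)=\Hom(T,\K)=0$ by (O1). Statements (2), (3) and (4) follow.
\end{proof}

\section{Shortening the Hodge filtration}

\begin{thm}\label{thm:main}
Let $V$ be a non-rigid irreducible variation on $X=\PP^1-D$. The minimum of the
lengths of the Katz transforms of $V$ is $\ell(V)$.
\end{thm}

Note that no new punctures are needed, and no roots of unity outside $\mu_N$.

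\begin{proof}
All the transforms have the same $\ell$ by corollary~\ref{cor:invariance}. They have
length at least $\ell$ by lemma~\ref{lemma:extreme}. Replace $V$ by a transform of
minimal length $m$, chosen so that the rank of its top Hodge bundle $T=\V^t$ is as
small as possible. Let $B=\V^b$ be the bottom Hodge bundle, so that $m=t-b$.

Suppose that $m>\ell(V)$. Then $T$ and $B$ satisfy (O1) and (O2), by
lemma~\ref{lemma:TB}. Let $\K$ be as in theorem~\ref{thm:K}, and let $K$ be the
corresponding irreducible unitary variation on $X-\{y\}$, placed in bidegree
$(0,0)$. By part (1) of that theorem, $\rk(A_y-1)=1$. By part (2) and
lemma~\ref{lemma:extreme}, $K$ is rigid. So proposition~\ref{prop:kernel} gives a
Katz transform $V'$ of $V$ which, after renumbering, satisfies
$$V'_y\cong IH(\Hom(K,V)).$$
The Hodge bundles of $\Hom(K,V)$ are $\K^*\otimes\V^p$. By lemma~\ref{lemma:extreme},
the Hodge indices of $V'$ lie in $[b,t+1]$, and
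$$\dim Gr_F^bV'_y=\dim\Ext^1(\K,B)=0,$$
$$\dim Gr_F^{t+1}V'_y=\dim\Ext^1(T,\K)<\rk T.$$
Thus either $\len V'<m$, or $\len V'=m$ and the top Hodge bundle of $V'$ has smaller
rank than $T$. Both contradict the choice of $V$.
\end{proof}

\begin{cor}\label{cor:weightone}
A non-rigid irreducible variation $V$ on a punctured line is a Katz transform of a
variation with Hodge types in $\{(1,0),(0,1)\}$ if and only if $\len IH(\End V)\le3$.
\end{cor}

The variations with $\ell=0$ are the minimal energy local systems of Wu \cite{wu},
which generalize those of \cite{dt,tt}. For these the theorem yields a unitary
transform. In general $\ell(V)$ gives no upper bound for the length of $V$ itself.

\begin{ex}
Let $N$ be even and let $V$ be non-rigid. Add two points to $D$, twist by the
character with monodromy $-1$ at just these points, and apply $MC_{-1}$. Apply
lemma~\ref{lemma:extreme} to \eqref{eq:fibre}. Both of the bundles $E$ that occur
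there have $\deg E\le0$ and $\epsilon(E)\ge\frac32\rk E$. So $h^1(E)>0$ by
\eqref{eq:RR}. Thus the length goes up by one, while $\ell$ is unchanged.
\end{ex}

The following lemma explains the condition in corollary~\ref{cor:weightone}. It
holds in any genus. Suppose that $V$ is non-rigid with finite local monodromy, so
that it is a local system on the compact orbifold $\X$. Its monodromy lies in the
group $U(p,q)$ of the polarization. The tangent space at $V$ to the $U(p,q)$
character variety of $\X$ is the real form of $IH(\End V)$.

\begin{lemma}\label{lemma:open}
Suppose that $V$ belongs to a $C^\infty$ family of variations, for a varying complex
structure on $\X$, whose map to the $U(p,q)$ character variety is a submersion at
$V$. Then $\ell(V)\le1$.
\end{lemma}

\begin{proof}
Trivialize the family as a graded $C^\infty$ bundle near $V$. Whatever the complex
structure, the flat connection of a variation changes the Hodge index by at most
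one. So the derivatives of the family of connections are closed $1$-forms with
values in $F^{-1}\End V$. Their classes lie in $F^{-1}IH(\End V)$, and by hypothesis
they span $IH(\End V)$ over $\C$.
\end{proof}

Uniformization gives the basic example of such a family. By
corollary~\ref{cor:weightone} and lemma~\ref{lemma:TB}~(3), every irreducible member
at which a family is submersive in this way is, up to Katz operations, the
monodromy of an equivariant holomorphic map to a bounded symmetric domain.

\section{Geometric origin}

In this section $g$ is arbitrary. A local system is {\em of geometric origin} if,
over a dense open set $X_0\subseteq X$, it is a subquotient of $R^if_*\C$ for some
smooth projective $f:Z\to X_0$.

This property is clearly preserved by twists of finite order. It is also preserved
by $MC_\lambda$. Indeed, by Deligne's degeneration and semisimplicity theorems, such
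a $V[-i]$ is a summand of $Rf_*\C$. So $C_\lambda V$, formed on $X_0$, is a summand of
$R^{i+1}h_!\C$, where $h$ is the projection to $y$ of
$$\{(z,y,u)\in Z\times X_0\times\C^*\mid u^N=y-f(z)\}.$$
The part of weight $i+1$ occurs in the cohomology of a smooth projective
compactification of $h$ over a smaller open set.

\begin{thm}\label{thm:simpson}
Let $k\subset\C$ be an imaginary quadratic field. Let $V$ be an irreducible variation
on a smooth curve, whose underlying local system is the complexification of a local
system of finitely generated $\OO_k$-modules. If $g=0$, assume that the local
monodromy eigenvalues lie in $k$. If $\len IH(\End V)\le3$, then $V$ is of geometric
origin.
\end{thm}

\begin{proof}
The rigid case is \cite[8.4.1]{katz}. So assume that $V$ is not rigid.

If $g>0$, then $\len V\le1$ by lemma~\ref{lemma:TB}. If $g=0$, take $\mu_N$ to be the
group of roots of unity in $k$. Katz operations then preserve the existence of an
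$\OO_k$-structure. For $MC_\lambda$, one takes the image of $R^1q_!\to R^1q_*$ with
coefficients in $\OO_k$. The operations are invertible and preserve geometric
origin. So by theorem~\ref{thm:main} we may again assume that $\len V\le1$.

Renumber $V$ so that its types lie in $\{(1,0),(0,1)\}$. Let $V_\Z$ be the
$\OO_k$-structure modulo torsion, regarded as a local system of abelian groups. Then
$V_\Z\otimes\C=V\oplus\bar V$, so $V_\Z$ is an integral variation of weight one. By
Schur's lemma, the flat Hermitian forms on $V_\Z\otimes\Q$ with values in $k$ form a
one dimensional $\Q$-vector space. So the polarization of $V$ can be scaled to take
values in $k$. A real multiple of its imaginary part is then a rational polarization
of $V_\Z$. Hence $V_\Z$ is the first cohomology of an abelian scheme over $X$
\cite[4.4.3]{deligne-hodge}, and $V$ is a summand of its complexification.
\end{proof}

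For a variation defined over $\Z$, it is natural to consider only those deformations
which preserve the bilinear form. This means replacing $\End V$ by $\wedge^2V$ in
even weight, and by $\Sym^2V$ in odd weight. To pass between these, we need a variant
of lemma~\ref{lemma:parseval}.

\begin{lemma}\label{lemma:swap}
Let $V$ be an irreducible variation of rank at least two on a punctured line, and
let $U=MC_{-1}V$. Then $IH(\wedge^2U)\cong IH(\Sym^2V)(-1)$.
\end{lemma}

\begin{proof}
Let $w$ be the weight of $V$. On
$$Z=\{(x,x',y)\in X\times X\times\PP^1\mid y\not=x,x'\}$$
we have the variation $H=V(x)\otimes L_{-1}(y-x)\otimes V(x')\otimes L_{-1}(y-x')$,
which extends across $y=\infty$. Exchanging $x$ and $x'$ gives an involution of
$Gr^W_{2w+3}H^3_c(Z,H)$. We compute its invariants in two ways.

First project to $(x,x')$. The fibres have no compactly supported cohomology when
$x\not=x'$. When $x=x'$, the fibre is an affine line and $H$ is constant on it. So
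$H^3_c(Z,H)=H^1_c(X,V\otimes V)(-1)$, and the invariants are $IH(\Sym^2V)(-1)$.

Next project to $y$. By the K\"unneth formula, the compactly supported cohomology of
each fibre lies in degree two and has weights at most $2w+2$. So the fibres over $D$
do not affect the part of weight $2w+3$, which is therefore
$Gr^W_{2w+3}H^1_c(X,C_{-1}V\otimes C_{-1}V)$. The kernel $J$ of
$(C_{-1}V)^{\otimes2}\to U^{\otimes2}$ has weights at most $2w+1$. Its part of weight
$2w+1$ is a sum of twists of $U$ by degenerate local systems of rank one, and so has
no coinvariants. Hence $H^1_c(X,J)$ and $H^2_c(X,J)$ have weights at most $2w+2$, and
we obtain $IH(U\otimes U)$. Each factor $U$ comes from cohomology of degree one, so the
involution acts on $U\otimes U$ by minus the flip. The invariants are
$IH(\wedge^2U)$.
\end{proof}

\begin{thm}\label{thm:selfdual}
Let $V$ be an absolutely irreducible polarized integral variation of Hodge structure
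on a smooth curve, with nonnegative Hodge indices. Then $V$ is of geometric origin in
each of the following cases.
\begin{enumerate}
\item $V$ has weight two, its local eigenvalues are $\pm1$, and
$\len IH(\wedge^2V)\le3$.
\item $V$ has weight three, each local monodromy is unipotent up to sign, and
$\len IH(\Sym^2V)\le3$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $N=2$. Let $B=\V^0$ and $r=\rk B$.

Consider (1). If $r=0$, the monodromy is finite. If $r=1$, apply the Kuga-Satake
construction \cite{deligne-k3} to $V\oplus\Z(-1)$. On a finite \'etale cover, this
embeds $V$ into the endomorphisms of the first cohomology of an abelian scheme, so
$V$ is of geometric origin. Now let $r\ge2$. The top Hodge bundle is $T=B^*$, so
$H^0(B\otimes B)=0$ by lemma~\ref{lemma:TB}. The real Hodge structure $IH(\wedge^2V)$
has weight five and length at most three. So $H^1(\wedge^2B)=0$ by
lemma~\ref{lemma:extreme}, and $\chi(\wedge^2B)=0$. Since $\deg B<0$, this forces $g=0$
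by \eqref{eq:RR}. Write $\deg B=-\delta/2$. The $(-1)$-eigenspaces of a stabilizer on
$\wedge^2B$ and on $\Sym^2B$ have the same dimension, so these bundles have the same
$\epsilon$. Thus
$$0=2\chi(\wedge^2B)=(r-1)(r-\delta)-2\epsilon,\qquad
2\chi(\Sym^2B)=(r+1)(r-\delta)-2\epsilon.$$
The first equation gives $r\ge\delta$, and then the second gives $\chi(\Sym^2B)\ge0$.
Therefore $\Ext^1(T,B)=H^1(B\otimes B)=0$. By lemma~\ref{lemma:TB},
$\len IH(\End V)\le3$, and theorem~\ref{thm:simpson} applies.

Consider (2). If $r=0$, then $V(1)$ comes from an abelian scheme. Otherwise
$H^1(\Sym^2B)=0$ by lemma~\ref{lemma:extreme}, and again $g=0$. After a quadratic
twist, the monodromy is unipotent at the finite points. Every stabilizer acts on $B$
by a scalar, so $B$ is a line bundle tensored with a pullback from $\PP^1$. Hence
$B=\bigoplus\OO(-\frac{k_i}{2}\infty)$, with integers $k_i>0$. The vanishing of
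$H^1(\OO(-k_i\infty))$ gives $k_i=1$. The Hodge bundle of $L_{-1}(y-\cdot)$ is
$\OO(\frac12y-\frac12\infty)$. Its tensor product with $B$ is a sum of copies of
$\OO(\frac12y-\infty)$, which has no $H^1$. By \eqref{eq:fibre} and
lemma~\ref{lemma:extreme}, the integral variation $U=MC_{-1}V$, of weight four, has
$Gr_F^0U=0$. So $U(1)$ satisfies the hypotheses of (1), by (K1) and
lemma~\ref{lemma:swap}. Therefore $U$ is of geometric origin, and so is
$V\cong MC_{-1}U$.
\end{proof}

Theorem~\ref{thm:main} applies to each Galois conjugate of an integral variation
over an arbitrary number field. However, different conjugates may call for different
sequences of operations, whereas an abelian scheme requires one sequence that shortens
all of them. This is the reason for the hypothesis on $k$ in
theorem~\ref{thm:simpson}, and I do not know how to remove it. Nor do I have a form of
theorem~\ref{thm:main} for monodromy groups other than $GL_n$, beyond
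theorem~\ref{thm:selfdual}.

\end{document}
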